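# Shimura F-crystals over a given curve and p-adic density of Hecke eigenvalues

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let $X$ be a curve over a finite field of characteristic $p$, and let $G$ be a split simple group whose Coxeter number is less than $p-1$. We prove weak approximation for $F$-crystals with $G$-structure on $X$: if one logarithmic pole is allowed, then finitely many fibres can be prescribed modulo any power of $p$, with full monodromy. The theorem covers the minuscule and the principal Hodge types and, for simply laced $G$, all the types allowed by the theorem of Drinfeld and Kedlaya. It solves the integral Manin problem for these types. It also shows that the Hecke eigenvalues of cusp forms over a function field are $p$-adically dense in the region given by V. Lafforgue's estimates.

## §1. Introduction

Let $G$ be a split, simply connected, almost simple group scheme over $\mathbb Z_p$. Let $\mathfrak g$ be its Lie algebra and $h$ its Coxeter number. **Throughout, $p>h+1$.** Fix a split maximal torus $T$ and a Borel subgroup $B\supset T$, with set of simple roots $\Delta$. Let $H$ be a split reductive group with derived group $G$, and let $\mu$ be a dominant cocharacter of $H$. It defines a grading $\mathfrak g=\bigoplus\mathfrak g_i$. Let $L,U^+,U^-,P$ be the subgroups of $G$ with Lie algebras $\mathfrak l=\mathfrak g_0,\ \mathfrak g_{>0},\ \mathfrak g_{<0},\ \mathfrak g_{\le0}$. We assume:

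**(H1)** $\langle\alpha,\mu\rangle\le1$ for all $\alpha\in\Delta$, and the set $I=\{\alpha\in\Delta\mid\langle\alpha,\mu\rangle=1\}$ is non-empty;

**(H2)** if $\alpha\in I$ and $\chi$ is a root of $L$, then $\chi+2\alpha$ is not a root.

Condition (H2) is automatic if $G$ is simply laced, if $\mu$ is minuscule, or if $I=\Delta$. We write $V=\mathfrak g_{-1}=\bigoplus_{\alpha\in I}V_\alpha$, where $V_\alpha$ is spanned by the root spaces in whose roots $\alpha$ has coefficient $-1$.

Let $E/\mathbb Q_p$ be a finite extension, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbb F$. A bar denotes reduction mod $\varpi$. Let $X$ be a smooth, projective, connected curve over a finite field of characteristic $p$, with function field $K$. For a closed point $x$, let $k_x$ be the residue field, $K_x$ the completion of $K$, and $\Pi_x$ the absolute Galois group of $K_x$.

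### 1.1. Crystals of type $\mu$

Over a perfect field $k$, an element $g\in G(W(k))$ defines the $F$-crystal with $H$-structure $g\mu(p)\sigma$. Shimura $F$-crystals arise for minuscule $\mu$; Vasiu classified their truncations mod $p$ in [23]. We now describe families.

A *base* is a flat, $p$-adically complete $\mathbb Z_p$-algebra $R$ with a Frobenius lift $\sigma$. It is a lift of an affine open of $X$, or $R_x=W(k_x)[[t]]$, or the completion $\mathcal K_x$ of $R_x[1/t]$. In the last two cases $t$ lifts a fixed uniformizer lying in $K$, and $\sigma(t)=t^p$. Let $\Omega$ be the module of continuous differentials and let $\sigma_1=p^{-1}\sigma^*:\Omega\to\Omega$. A *coefficient ring* is a local $\mathcal O$-algebra $\Lambda$ with residue field $\mathbb F$ that is finitely generated as a module. A subscript $\Lambda$ means $\otimes_{\mathbb Z_p}\Lambda$, and $\sigma$ is $\Lambda$-linear. Statements proved for finite rings $\Lambda$ are extended to the others by passage to the limit.

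Let $\mathcal G$ be the Bruhat–Tits group scheme [3] attached to $G\cap\mu(p)^{-1}G\mu(p)$. It has two homomorphisms $\iota_0,\iota_1:\mathcal G\to G$, generically the identity and conjugation by $\mu(p)$. Its $p$-adic completion is that of its big cell $U^+\times L\times U^-$. The lattice $\mathfrak a=\mathfrak g\cap p^{-1}\mathrm{Ad}\,\mu(p)^{-1}\mathfrak g$ contains $\mathrm{Lie}\,\mathcal G$. It has two maps to $\mathfrak g$: the inclusion $\jmath_0$, and $\jmath_1=p\,\mathrm{Ad}\,\mu(p)$.

A *crystal* (of type $\mu$) over $R$ with coefficients in $\Lambda$ is a pair $g\in G(R_\Lambda)$, $A\in\mathfrak a\otimes\Omega_\Lambda$ such that
$$dg\,g^{-1}+\jmath_0A=\mathrm{Ad}(g)\,\sigma_1\jmath_1A.\tag{1}$$
Isomorphisms are given by the elements $k\in\mathcal G(R_\Lambda)$, acting by
$$k\cdot(g,A)=\big(\iota_0(k)\,g\,\sigma(\iota_1k)^{-1},\ \mathrm{Ad}(k)A-dk\,k^{-1}\big).\tag{2}$$
We also allow objects obtained from such pairs by étale descent. For $\Lambda=\mathcal O$, equation (1) says that $g\mu(p)\sigma$ is horizontal for $d+A$, and the lattice $\mathfrak a$ expresses Griffiths transversality.

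A crystal is *ordinary* if $g\in U^+LU^-$. A crystal over $R_x$ is *admissible* if it is ordinary over $\mathcal K_x$ and
$$\mathrm{Ad}(\bar g)y\notin\mathfrak g_{\ge2}[[t]]+t^{p-1}\mathfrak g[[t]]\quad\text{for all non-zero }y\in\mathfrak g_{\le1}\otimes k_x\otimes\mathbb F.\tag{3}$$
Condition (3) is empty for minuscule $\mu$.

Let $v$ be a closed point. A *crystal on $(X,v)$* consists of crystals with coefficients in $\mathcal O$ on the members of an affine cover of a formal lift of $X$. Their $G$-torsors are glued compatibly with the connections and the Frobenius structures. Near $v$ one uses $\Omega(\log v)$ and $\sigma(t)=t^p$. Each representation of $H$ then gives an overconvergent $F$-isocrystal on $X\setminus\{v\}$ (see [10]). The crystal has *full monodromy* if the $F$-isocrystal attached to $\mathfrak g$ has monodromy group $G^{\rm ad}$.

In the following three theorems, $S$ is any finite set of closed points of $X$ and $m$ is any positive integer.

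### 1.2. Basic Theorem A

*For $x\in S$, let $\mathcal C_x$ be an admissible crystal over $R_x$ with coefficients in $\mathcal O$. Then there are a closed point $v\notin S$ and a generically ordinary crystal on $(X,v)$ with full monodromy whose restriction to each $R_x$, $x\in S$, is given by a pair congruent to $\mathcal C_x$ modulo $(p^m,t^m)$.*

### 1.3. Basic Theorem B

**(a)** *For $x\in S$, let $g_x\in G(W(k_x)\otimes\mathcal O)$ be arbitrary. Then there are $v\notin S$ and a generically ordinary crystal on $(X,v)$ with full monodromy whose fibre at each $x\in S$ is given by an element congruent to $g_x$ mod $p^m$.*

**(b)** *Let $\mathcal O=\mathbb Z_p$. Any finitely many isomorphism classes of $F$-crystals $g\mu(p)\sigma$, $g\in G(W(\overline{\mathbb F}_p))$, occur among the geometric fibres of a single crystal of this kind.*

By [7], a generically ordinary crystal with full monodromy can exist only if $\langle\alpha,\mu\rangle\le1$ for all $\alpha\in\Delta$. So for simply laced $G$ the theorem treats all the non-central $\mu$ for which it could hold.

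### 1.4. Basic Theorem C

Fix an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$ and an embedding of $\overline{\mathbb Q}\subset\mathbb C$ into $\overline{\mathbb Q}_\ell$, where $\ell\ne p$. Let $\mu_0$ be half the sum of the positive coroots. The valuation, normalized to be $1$ on $p$, attaches to a semisimple class $c$ of $G(\overline{\mathbb Q}_p)$ a dominant rational cocharacter $\nu(c)$. Put $\mathcal D_x=\{c\mid\nu(c)\le[k_x:\mathbb F_p]\,\mu_0\}$.

**(a)** *Let $2\le n<p-1$. Let $c_{x,i}\in\overline{\mathbb Z}_p$ be arbitrary, for $x\in S$ and $1\le i<n$. Then there is a cuspidal automorphic representation of $PGL_n(\mathbb A_K)$, unramified outside one place $v\notin S$, on which each standard Hecke operator $T_{x,i}$ has eigenvalue congruent to $c_{x,i}$ mod $p^m$.*

**(b)** *Consider the continuous homomorphisms $\pi_1(X\setminus\{v\})\to G(\overline{\mathbb Q}_\ell)$ with Zariski dense image, for all $v\notin S$. The tuples of their Frobenius classes at $S$ are dense in $\prod_{x\in S}\mathcal D_x$.*

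The eigenvalues in (a) are always integral and the classes in (b) always lie in $\mathcal D_x$, by V. Lafforgue [12] and Drinfeld–Kedlaya [7]. The theorem therefore determines the $p$-adic closures exactly. As $\nu$ is locally constant, we get:

**Corollary 1.1.** *Given dominant rational cocharacters $\nu_x\le\mu_0$ for $x\in S$, there is a local system as in (b) whose Newton point at each $x\in S$ is $\nu_x$.*

### 1.5. On literature

Manin's problem asks which $F$-crystals occur in geometry. For abelian varieties and Shimura varieties see [17], [24] and [11]. These works rely on Shimura varieties, hence on $\mu$ being minuscule. The mod $p$ classification of [23] has been extended to every $\mu$ in [18], but in general there is no Shimura variety in which to look for the classes. Basic Theorem B supplies families that contain them, and by [1] these families are automorphic.

Fibres of irreducible overconvergent $F$-isocrystals have been computed in explicit cases, such as the hypergeometric systems of [7, App. A] and the Bessel $F$-isocrystals of [26]. Rank two crystals on curves are constructed by successive lifting in [16] and [13]. We know of no earlier result that prescribes the fibres mod $p^m$ on a given curve, even in rank two.

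Removing an obstruction by ramification at primes chosen through Chebotarev's theorem is Ramakrishna's method [19]. Its closest form to our work is the relative deformation theory of [8], in which the characteristic of the global field is different from $p$. Proposition 2.1 is a form of Serre–Tate theory; compare [4] and [7, §3]. The use of $\mathcal G$ follows [23] and [14]. Lemma 3.3 uses the gauge argument of Drinfeld and Sokolov.

### 1.6. On contents and proofs

Section 2 shows that an ordinary crystal amounts to a Galois representation $\rho$ with values in $L$ and a Kummer class $q$ with coefficients in $V$. Section 3 studies formal discs. Section 4 globalizes $\rho$, after adding non-ordinary points.

The obstruction to globalizing $q$ lies in $H_1(\pi_1,V)$, and a pole at $v$ changes it by a term that depends only on a Frobenius element at $v$. In Section 5 we replace this element by an arbitrary $\gamma\in\pi_1$. The resulting equation is Fredholm, of index zero modulo conjugation. We choose $\gamma$ so that the given local crystals are a non-degenerate solution. In Section 6 we approximate $\gamma$ by a Frobenius element and apply Newton's method. We do not treat $p\le h+1$, and we give no bound on the degree of $v$.

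## §2. Ordinary crystals

We classify ordinary crystals, and then study how their invariants depend on the Frobenius lift and on small perturbations.

### 2.1. The deformation complex

Vary $(g,A)$ to $((1+u)g,A+a)$, and put $\nabla=d+\mathrm{ad}(\jmath_0A)$. Linearizing (2) and (1) gives a complex $C$ in degrees $0,1,2$:
$$\mathrm{Lie}\,\mathcal G\otimes R_\Lambda\to(\mathfrak g\otimes R_\Lambda)\oplus(\mathfrak a\otimes\Omega_\Lambda)\to\mathfrak g\otimes\Omega_\Lambda,$$
$$\partial\xi=(\iota_0\xi-\mathrm{Ad}(g)\sigma\iota_1\xi,\ [\xi,A]-d\xi),\qquad\partial(u,a)=\nabla u+\jmath_0a-\mathrm{Ad}(g)\sigma_1\jmath_1a.$$
The group $H^1(C)$ classifies first order deformations, and $H^2(C)$ contains the obstructions. We identify $\mathrm{Lie}\,\mathcal G$ and $\mathfrak a$ with $\bigoplus\mathfrak g_i$ by rescaling each degree by a power of $p$. Modulo $p$ we then have
$$\iota_0\xi=\xi_{\ge0},\quad\iota_1\xi=\xi_{\le0},\quad\jmath_0a=a_{\ge-1},\quad\jmath_1a=a_{\le-1}.$$
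Also modulo $p$, the action (2) on the component $A_{-1}$ depends only on the component of $k$ in $L$.

### 2.2. Normal pairs

Call a pair *normal* if $g\in P$. As $\iota_1$ is a $p$-adic contraction on $U^+$, an ordinary pair is made normal by a unique $k\in U^+(R_\Lambda)$. Hence isomorphisms between normal pairs lie in $LU^-$. For a normal pair, (1) expresses $A_{>0}$ as $p$ times a semilinear function of $A_{>0}$, so $A_{>0}=0$. The image $l\in L$ of the normalized $g$ is the *$L$-part*. Modulo $p$ it is the middle factor of $g=g^+lg^-$.

The complex of a normal pair is filtered by the degrees $\le i$. Let $C^-$ be the subcomplex of negative degrees. Put $\varphi=\mathrm{Ad}(l)\sigma$ and $\varphi_1=\mathrm{Ad}(l)\sigma_1$. Modulo $p$ the graded pieces are as follows.

| degree | $\partial\xi$ | $\partial(u,a)$ |
|---|---|---|
| $i\ge1$ | $(\xi,-\nabla\xi)$ | $\nabla u+a$ |
| $i=0$ | $(\xi-\varphi\xi,-\nabla\xi)$ | $\nabla u+a$ |
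| $i=-1$ | $(-\varphi\xi,0)$ | $\nabla u+a-\varphi_1a$ |
| $i\le-2$ | $(-\varphi\xi,0)$ | $\nabla u-\varphi_1a$ |

If $M'$ is the module spanned by $\varphi(M)$, the Cartier operator $\mathsf C$ gives an exact sequence
$$0\to M\xrightarrow{\varphi}M'\xrightarrow{\nabla}M'\otimes\Omega\xrightarrow{\mathsf C}M\otimes\Omega\to0,\qquad\mathsf C\varphi_1=1.\tag{4}$$
So $\mathrm{gr}_iC$ is acyclic for $i\ne0,-1$, first mod $p$ and then for all $\Lambda$.

The equation $kl\sigma(k)^{-1}=1$ defines an étale $L(\Lambda)$-torsor $\rho$, and $\mathrm{gr}_0C$ computes the cohomology of the associated local system $\mathfrak l_\Lambda$. For a finite $p$-primary local system $M$, let $M^*$ be its Pontryagin dual and let $M(1)$ be the Cartier dual of $M^*$. The Kummer sequence identifies the flat cohomology group $H^{i+1}(M(1))$ with $H^i_{\text{ét}}(M\otimes\mathbb G_m)$.

**Proposition 2.1.** *The complex $C^-$ computes $H^*(V_\Lambda(1))$. The groupoid of ordinary crystals over $R$ is equivalent to the groupoid of pairs $(\rho,q)$, where $\rho$ is an $L(\Lambda)$-torsor on $\mathrm{Spec}(R/p)$ and $q\in H^1(V_\Lambda(1))$. If a logarithmic pole at $v$ is allowed, the equivalence holds with $q$ defined only away from $v$.*

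**Proof:** The assertions are étale local, so we may assume $l=1$. Then $A_0=\sigma^*A_0$, so $A_0=0$. For a unit $f$ with lift $\tilde f$, the pair
$$\big(p^{-1}\log(\sigma(\tilde f)/\tilde f^p),\ d\log\tilde f\big)\tag{5}$$
satisfies $du+a=\sigma_1a$. Changing the lift changes it by a coboundary. This defines a map from $V_\Lambda\otimes\mathbb G_m$ to the first cohomology sheaf of $\mathrm{gr}_{-1}C$. The map is an isomorphism and the other cohomology sheaves vanish. Indeed, by dévissage and (4) this reduces to the exact sequence of étale sheaves
$$0\to\mathbb G_m/p\xrightarrow{d\log}\Omega/p\xrightarrow{\mathsf C-1}\Omega/p\to0.$$

The components of degree $-1$ of $(g,A)$ form a cocycle, and $q$ is its class. Since $\mathrm{gr}_iC$ is acyclic for $i\le-2$, a solution of (1) in degrees $>i$ extends to degree $i$, uniquely up to unique isomorphism. This gives the equivalence. The logarithmic case uses the logarithmic Cartier operator in the same way. ∎

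**Lemma 2.2.** *Let $\Lambda=\mathcal O$, and let $\sigma'$ be a second Frobenius lift of $R$. The Taylor isomorphism turns an ordinary crystal for $\sigma$ into an ordinary crystal for $\sigma'$ with the same invariants $(\rho,q)$.*

**Proof:** We work with an étale coordinate $t$, over the completion of a pro-étale cover on which $l=1$. The Taylor isomorphism is parallel transport along $\sigma(t)+s(\sigma'(t)-\sigma(t))$, from $s=0$ to $s=1$. After conjugation by $\mu(p)$, it is the ordered exponential of a series $\sum_np^nM_ns^n$ with integral $M_n\in\mathfrak g_{<0}$.

Its coordinates in $U^-$ are integral combinations of iterated integrals of length $j\le h-1$. A term of total degree $N$ in $s$ contributes $p^N$ divided by a divisor of $(j+N)!$. This is integral, because $v_p((j+N)!)\le(j+N-1)/(p-1)<N+1$. So the new pair is a crystal. In degree $-1$ the cocycle $(u,a)$ becomes $(u+p^{-1}\int_\sigma^{\sigma'}a,\ a)$. This operation preserves coboundaries and carries (5) for $\sigma$ to (5) for $\sigma'$. ∎

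### 2.3. Perturbations

Let $\mathcal C$ be a crystal over $R_x$ that is ordinary over $\mathcal K_x$. A *frame* is a trivialization of its torsor over a separable closure of $K_x$. A framed crystal has invariants $\rho:\Pi_x\to L(\Lambda)$ and $q(\mathcal C)\in H^1(K_x,V_\Lambda(1))$. By Proposition 2.1 it has no automorphisms.

Let $\Lambda$ be finite, and let $k$ make $\mathcal C$ normal over $\mathcal K_x$. We write $\mathcal C_n\to\mathcal C$ if the pairs $\mathcal C_n$ converge $t$-adically to $\mathcal C$ and each $k\cdot\mathcal C_n$ is normal with the same $L$-part as $k\cdot\mathcal C$. Then $\mathcal C_n$ inherits the frame and the representation $\rho$.

The group $H^1(K_x,V_\Lambda(1))$ is compact: it is a closed subgroup of $V_\Lambda\otimes K'^\times$, where $K'$ splits $\rho$. This topology is the quotient topology from the cocycles of $\mathrm{gr}_{-1}C$. To see this, note that $\xi\mapsto\sigma\xi-p\xi$ is proper, so the coboundaries are closed; then (5) is a continuous bijection from a compact group to a Hausdorff one. In particular $q(\mathcal C_n)\to q(\mathcal C)$.

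**Lemma 2.3.** *Let $\Lambda'$ be a quotient of the finite ring $\Lambda$, possibly zero. Let $\mathcal C'_n\to\mathcal C\otimes\Lambda'$, and let $q_n\to q(\mathcal C)$ be lifts of the classes $q(\mathcal C_n')$. For large $n$ there are lifts $\mathcal C_n$ of $\mathcal C_n'$ with $\mathcal C_n\to\mathcal C$ and $q(\mathcal C_n)=q_n$.*

**Proof:** We work with normal pairs over $\mathcal K_x$. A continuous surjective homomorphism of second countable locally compact groups is open, so convergent sequences lift along it.

Apply this first to the surjection $Z^1(\Lambda)\to H^1(\Lambda)\times_{H^1(\Lambda')}Z^1(\Lambda')$ for $\mathrm{gr}_{-1}C$. This gives the components of degree $-1$. Lift the lower components in any convergent way. The error in (1) tends to $0$ and vanishes over $\Lambda'$. As $\mathrm{gr}_iC^1\to\mathrm{gr}_iC^2$ is onto for $i\le-2$, we remove the error degree by degree, with corrections that tend to $0$ and vanish over $\Lambda'$. Finally apply $k^{-1}$. The resulting pairs converge to $\mathcal C$, so for large $n$ they have no poles. ∎

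## §3. Crystals over a formal disc

We first prove that admissible crystals are unobstructed and compute a local index. We then construct three kinds of admissible crystals.

### 3.1. Smoothness and the local index

**Lemma 3.1.** *An admissible crystal with coefficients in $\mathbb F$ has $H^2(C)=0$. Hence admissible crystals, framed or not, lift along all surjections of coefficient rings.*

**Proof:** The image of $\partial$ is compact. Through residues and a perfect invariant form on $\mathfrak g$, a non-zero character of its cokernel is given by a Laurent series $w$ with values in $\mathfrak g$ and a pole of order $N\ge1$. Put $y=\mathrm{Ad}(g)^{-1}w$. We denote the coefficient of $t^{-n}$ by a superscript $(n)$.

Orthogonality to the $\nabla u$ says that $\nabla w$ is regular. By (1), $dy+[\sigma_1\jmath_1A,y]$ is then regular. As $\sigma_1\jmath_1A$ is divisible by $t^{p-1}$, we get $N=pn$ and $t^Ny\equiv y^{(N)}\bmod t^p$.

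Orthogonality to the $\partial(0,a)$ says that $w_{\le0}$ is regular and that $y^{(pj)}_{\ge1}=\sigma(w_1^{(j)})$ for all $j\ge1$. So $y^{(N)}\in\mathfrak g_{\le1}$, and $w_1$ has a pole of order at most $n$. As $N-n\ge p-1$, the element $\mathrm{Ad}(g)y^{(N)}\equiv t^Nw$ lies in $\mathfrak g_{\ge2}$ modulo $t^{p-1}$. This contradicts (3). ∎

Fix a framed admissible crystal with coefficients in $\mathbb F$. Let $\mathcal H_x\subset H^1(\Pi_x,\bar{\mathfrak l})$ be the space of those first order deformations of $\bar\rho$ that come from deformations of the crystal. Let $T_x^0$ be the space of framed first order deformations in which $\bar\rho$ stays constant. The variation of $q$ is a linear map $\delta:T^0_x\to H^1(K_x,\bar V(1))$. We put $\mathrm{ind}=\dim\ker-\dim\mathrm{coker}$ and $h^i=\dim H^i$.

**Proposition 3.2.** *The space $\mathcal H_x$ and the kernel and cokernel of $\delta$ are finite, and*
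$$\mathrm{ind}\,\delta=h^0(\Pi_x,\bar{\mathfrak l})-\dim\mathcal H_x-h^2(K_x,\bar V(1)).$$

**Proof:** Let $C$ and $C^\circ$ be the complexes over $\mathcal K_x$ and $R_x$. We construct a second compact open subcomplex $C^\dagger\subset C$, using the normal form. Choose lattices $M_i=t^{n_i}\mathfrak g_i[[t]]$, and let $M_i'$ be the span of $\varphi(M_i)$. In the four slots $(\xi;u,a;C^2)$ of degree $i$ take
$$(M_i';\,M'_i,\,M'_idt;\,M'_idt)\ \text{ if }i\ge0,\qquad(M_i;\,M'_i,\,M_idt;\,M'_idt)\ \text{ if }i<0.$$
If $\dots\gg n_1\gg n_0\gg0\gg n_{-1}\gg n_{-2}\gg\dots$, their sum $C^\dagger$ is a subcomplex.

By the table and (4), $\mathrm{gr}_iC^\dagger$ is acyclic for $i\ne-1$; for $i=0$ we use that $\varphi$ contracts $M_0'$. The inclusion $\mathrm{gr}_{-1}C^\dagger\to\mathrm{gr}_{-1}C$ is a quasi-isomorphism, because $\mathsf C$ is locally nilpotent on forms modulo $M_{-1}dt$. Thus $H^*(C^\dagger)=H^*(C^-)$, compatibly with the maps to $H^*(C)$.

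The alternating products of the volumes of the terms of $C^\dagger$ and of $C^\circ$ are equal. Indeed, the slot $\xi$ cancels the slot $a$, the slot $u$ cancels $C^2$, and the passage to normal form is unipotent.

If two spaces map to $H^1(C)$ with finite kernels and commensurable images, write $[M:M']$ for their relative dimension, kernels included. Comparing $C^\circ$ and $C^\dagger$ with their intersection and using Lemma 3.1, we get
$$[H^1(C^\circ):H^1(C^-)]=h^0(C^\circ)-h^2(C^-).$$
The image of $H^1(C^-)$ is the kernel of $H^1(C)\to H^1(\Pi_x,\bar{\mathfrak l})$, so $\mathcal H_x$ is finite. Forgetting the frame gives an exact sequence
$$0\to H^0(C^\circ)\to H^0(\Pi_x,\bar{\mathfrak l})\to T_x^0\to H^1(C^\circ)\to\mathcal H_x\to0.$$
The formula follows, as $\mathrm{ind}\,\delta=[T_x^0:H^1(C^-)]$. ∎

### 3.2. Arbitrary fibres

**Lemma 3.3.** *Every $g_0\in G(W(k_x)\otimes\mathcal O)$ is the value at $t=0$ of an admissible crystal.*

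**Proof:** We first work mod $\varpi$. Let $\mathfrak g(j)$ be the grading by height, and let $\mathfrak b,\mathfrak b^-$ be the Lie algebras of $B$ and of its opposite $B^-$. Put $e=\sum_{\alpha\in\Delta}e_{-\alpha}$ and $e_I=\sum_{\alpha\in I}e_{-\alpha}$. As $p>h$, the map $\mathrm{ad}\,e:\mathfrak g(j)\to\mathfrak g(j-1)$ is surjective for $j\le0$ and injective for $j\ge1$ (see [21]). Equation (1) holds, with $A_{\le-2}=0$, if
$$A:=-dg\,g^{-1}+t^{p-1}\mathrm{Ad}(g)e_I\,dt\ \in\ (e+\mathfrak b[[t]])\,dt.\tag{6}$$

Give $t^n\mathfrak g(j)$ the weight $n+j$, and start from $g=\exp(-te)\bar g_0$. Then $A/dt-e$ has weights $\ge0$. Let $\xi\in\mathfrak b^-[[t]]$ have weight $j+1\ge1$; in particular $\xi(0)=0$. Multiply $g$ on the left by an element of $B^-$ with leading term $\xi$. This changes $A/dt$ by $[\xi,e]-d\xi/dt$ in weight $j$, and otherwise only in higher weights. Modulo $\mathfrak b$ the change is arbitrary, as one sees by solving from the lowest height upwards. In the limit we reach (6) with $g(0)=\bar g_0$.

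Over each factor of $K_x\otimes\mathbb F$ write $g\in bwB^-$, with $b\in B$ and $w$ in the Weyl group. Then $\mathrm{Ad}(b)^{-1}A/dt\in\mathfrak b+\mathrm{Ad}(w)\mathfrak b^-$. This element has a non-zero component along each negative simple root, so $w=1$. Hence $g$ is generically ordinary.

Let $y$ be constant and let $y'=\mathrm{Ad}(g)y$. Then $\nabla y'\equiv0\bmod t^{p-1}$. Suppose that the components $y'(j)$ with $j\le0$ vanish mod $t^{p-1}$. By (6) and the injectivity of $\mathrm{ad}\,e$, induction gives $y'(j)\equiv0\bmod t^{p-1-j}$ for $1\le j\le h-1$. So $y=0$. This proves (3).

The same construction works over $\mathbb F[\epsilon]$, where $\epsilon^2=0$. So every first order deformation of the fibre extends to the crystal. By Lemma 3.1 we can now lift the crystal to $\mathcal O$ step by step, correcting the fibre at each step. ∎

### 3.3. Simple zeros

Let $W_L$ be the Weyl group of $L$, and let $u_\beta$ denote the root homomorphisms. For $\beta\in W_LI$, let
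$$s_\beta(f)=u_\beta(-f^{-1})\,\beta^\vee(f^{-1})\,u_{-\beta}(f^{-1})$$
be the image of $\begin{pmatrix}0&-1\\1&f\end{pmatrix}$ in the $SL_2$ of $\beta$. Let $\Lambda$ be $\mathbb F$ or $\mathbb F[\epsilon]$. We call $l\in L(K_x\otimes\Lambda)$ *simple* if, on each factor of $k_x[[t]]\otimes\Lambda$, it is either integral or of the form $b\,\beta^\vee(f^{-1})\,b'$. Here $b,b'$ are integral points of $L$, and $f$ is integral and reduces to a uniformizer mod $\epsilon$.

**Lemma 3.4.** **(a)** *Every simple $l$ is the $L$-part of an admissible crystal. First order deformations of $(b,f,b')$ lift to this crystal.*

**(b)** *For this crystal, with $\Lambda=\mathbb F$, the map $\delta$ is injective. The forms $d\log\delta(z)$, $z\in T_x^0$, are regular in the basis in which the unit-root Frobenius is $l\sigma$.*

**Proof:** Let $g_1=bs_\beta(f)b'$; on the factors where $l$ is integral, let $g_1=l$. Write $g_1=g^+lg^-$, and put $\pi_j=\mathrm{Ad}(g^+)\,\mathrm{pr}_{\le j}\,\mathrm{Ad}(g^+)^{-1}$. Root strings have at most four elements. So $\mathrm{Ad}(g^\pm)^{\pm1}$, $\mathrm{Ad}(l)$ and the $\pi_j$ become regular after multiplication by $f^3$. Note that $f^3$ divides $t^{p-1}$.

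By (H2), the form $\omega_1=-dg_1g_1^{-1}$ has values in $\mathfrak g_{\ge-1}$. Iteration gives a regular solution $\theta\in V\otimes\Omega$ of
$$\theta=(\omega_1)_{-1}+\mathrm{Ad}(l)\sigma_1\theta.$$
The form $\omega=\mathrm{Ad}(g^-)^{-1}\sigma_1\theta$ is regular and has values in $\mathfrak g_{<0}$. Every regular form is the sum of an exact form and an element of $\sigma_1\Omega$. So, degree by degree, we find a regular $g_2\in U^-$ and a regular $a\in\mathfrak g_{<0}\otimes\Omega$ with
$$a_{-1}=\theta,\qquad\omega=-dg_2\,g_2^{-1}+\mathrm{Ad}(g_2)\sigma_1a.$$
Put $g=g_1g_2$. Then $-dg\,g^{-1}+\mathrm{Ad}(g)\sigma_1a=\omega_1+\mathrm{Ad}(g^+l)\sigma_1\theta$. This form has values in $\mathfrak g_{\ge-1}$, and its component of degree $-1$ is $\theta$. We take it for $A_{\ge-1}$, and we take $A_{\le-1}=a$. Then (1) holds. All the choices lift from $\mathbb F$ to $\mathbb F[\epsilon]$.

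From now on $\Lambda=\mathbb F$. The map $\pi_j$ is the projector onto $\mathrm{Ad}(g)\mathfrak g_{\le j}$ along $\mathfrak g_{>j}$. If $y$ violated (3), then $\mathrm{Ad}(g)y=\pi_1\mathrm{Ad}(g)y$ would be divisible by $t^{p-4}$, which is impossible. This proves (a).

An element $z\in T_x^0$ is given by a regular cocycle $(u,a)$ and a meromorphic $\xi$ such that $(u,a)-\partial\xi\in C^-$. The class of this difference is $\delta(z)$. In particular
$$u-\xi_{\ge0}+\mathrm{Ad}(g)\sigma(\xi_{\le0})\in\mathrm{Ad}(g)\mathfrak g_{<0}.$$
Applying $\Theta=\mathrm{pr}_0\mathrm{Ad}(g)^{-1}\pi_0$ gives $\sigma(\xi_0)=\Theta(\xi_0-u)$. A pole of $\xi_0$ of order $n\ge1$ would give $pn\le n+3$, so $\xi_0$ is regular. Hence $d\log\delta(z)=a_{-1}-[\xi_0,A_{-1}]$ is regular.

If $\delta(z)=0$, we may assume $(u,a)=\partial\xi$. Applying $\pi_{-1}$ shows that $\sigma(\xi_{<0})$ has a pole of order at most $3<p$. So $\xi_{<0}$ is regular, and then so is $\xi_{>0}$. Thus $z=0$. ∎

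### 3.4. The Lubin–Tate crystal

Let $\alpha\in I$ and $f\in R_x\otimes\mathbb Z_p[\epsilon]$. For $g=s_\alpha(f)$, equation (1) has a unique solution $A$ with values in the $\mathfrak{sl}_2$ of $\alpha$, by $t$-adic iteration. Let $\mathcal L_\alpha$ be the crystal given by $f=t$. It is admissible, by the argument in the proof of Lemma 3.4 (a). For it, and for the deformations below, $q$ has values in $V_\alpha$.

**Lemma 3.5.** *Let $s\ge1$ be prime to $p$. There is a deformation $f=t+\epsilon t^k$ of $\mathcal L_\alpha$ whose representation is $(1+\epsilon p^j\eta\,\alpha^\vee)\rho$ for some $j$, where $\eta:\Pi_x\to\mathbb Z_p$ is a homomorphism whose reduction mod $p$ has Swan conductor $s$.*

**Proof:** The $L$-part is $\alpha^\vee(w^{-1})$, where $w=f-p/\sigma(w)$. Write $w=w_0(1+\epsilon F)$ and $y=t/w_0$. Then
$$y=1+pt^{-p-1}y\,\sigma(y),\qquad F=t^{k-1}y+(y-1)\sigma(F).$$
Solve these equations recursively as $y=\sum p^ay_a$ and $F=\sum p^aF_a$, with $y_a,F_a\in\mathbb Z[t^{\pm1}]$. Put $n_0=0$ and $n_{a+1}=pn_a+p+1$, so that $n_a+n_b\le n_{a+b}$. By induction the lowest term of $y_a$ is $t^{-n_a}$.

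Choose $j$ with $n_j-n_{j-1}>s$, and put $k=n_j+1-s$. We have $F_a=t^{k-1}y_a+\sum_{b\ge1}y_b\,\sigma(F_{a-b})$. By induction the lowest term of $F_a$ is $t^{k-1-n_a}$ for $a\le j$. The exponent is positive for $a<j$ and equals $-s$ for $a=j$.

Up to sign, the variation of $\rho$ is the class of $F$ in $\mathcal K_x/(\sigma-1)\mathcal K_x=\mathrm{Hom}(\Pi_x,\mathbb Z_p)$. Since $tR_x$ maps to zero there, the lemma follows. ∎

## §4. Globalizing the representation

For a non-empty finite set $D$ of closed points, put $Y=X\setminus D$ and $\Pi=\pi_1(Y)$. We recall some facts on $\Pi$, and then construct the representation.

### 4.1. Duality

Let $M$ be a finite $p$-primary $\Pi$-module. Then $H^2(\Pi,M)=H^2(\Pi_x,M)=0$. The groups $H^i_c(Y\otimes\overline{\mathbb F}_p,M)$ are finite, so the groups $H_c^i(Y,M)$ are finite with trivial Euler characteristic. Hence $\mathrm{res}:H^1(\Pi,M)\to\bigoplus_{x\in D}H^1(\Pi_x,M)$ has finite kernel and cokernel. If $M$ is an $\mathbb F$-vector space, then
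$$\mathrm{ind}(\mathrm{res})=h^0(\Pi,M)-\sum_{x\in D}h^0(\Pi_x,M).\tag{7}$$

We use flat duality in the following form ([15, Ch. III, §§6–8], [5]). Cup product makes $H^i(K_x,M(1))$ the Pontryagin dual of $H^{2-i}(\Pi_x,M^*)$. If $M$ is unramified at $x$, then $H^1(k_x[[t]],M(1))$ is the annihilator of the unramified classes. Finally, there is an exact sequence
$$H^1(Y,M(1))\to\bigoplus_{x\in D}H^1(K_x,M(1))\to H^1(\Pi,M^*)^*.\tag{8}$$

### 4.2. The construction mod $\varpi$

**Proposition 4.1.** *Let $S\ne\emptyset$, and let $\bar\rho_x:\Pi_x\to L(\mathbb F)$ be given for $x\in S$. There are a finite set $D\supset S$, a homomorphism $\bar\rho:\Pi\to L(\mathbb F)$ and, for $x\in D\setminus S$, framed crystals as in Lemma 3.4 with representations $\bar\rho|_{\Pi_x}$, such that:*

**(i)** *$\bar\rho|_{\Pi_x}$ is conjugate to $\bar\rho_x$ for $x\in S$;*

**(ii)** *the map $H^1(\Pi,\bar{\mathfrak l})\oplus\bigoplus_{x\in D\setminus S}\mathcal H_x\to\bigoplus_{x\in D}H^1(\Pi_x,\bar{\mathfrak l})$ is surjective;*

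**(iii)** *a class in $H^1(Y,\bar V(1))$ that lies in $\delta(T_x^0)$ at every $x\in D\setminus S$ is zero.*

**Proof: Step 1.** Consider the cocharacters $b\beta^\vee b^{-1}$ with $b\in L(\mathbb F_p)$ and $\beta\in W_LI$. The Dynkin diagram is connected and (H2) holds. So for each root $\chi$ of $L$ there is a $\beta$ with $\langle\chi,\beta^\vee\rangle=\pm1$. The commutator of $\beta^\vee(f)$ and $u_\chi(1)$ is $u_\chi(f^{\pm1}-1)$. As $G$ is simply connected, the images of our cocharacters therefore generate $L(k')$ for every field $k'\supset\mathbb F_p$. In the same way their differentials span $\bar{\mathfrak l}$.

A *block* is a list $(b\beta^\vee b^{-1})_{\beta\in W_L\alpha}$ with $b$ and $\alpha\in I$ fixed. Its sum $\zeta_\alpha$ is central in $L$. The image of $\mu$ in $G^{\rm ad}$ is a combination of the simple coroots with positive rational coefficients. Averaging over $W_L$ shows that it is such a combination of the $\zeta_\alpha$.

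Let $l_x\in L(K_x\otimes\mathbb F)$ have torsor $\bar\rho_x$. By the above we can choose a concatenation of blocks $\lambda_1,\dots,\lambda_n$ such that the map $\Psi(f)=\prod_j\lambda_j(f_j^{-1})$ has the following two properties. For each $x\in S$, we have $l_x=\Psi(f^x)$ for a point $f^x$ at which $\Psi$ is smooth. The sum $\zeta$ of all the blocks acts on $V$ with a single weight $-c<0$.

**Step 2.** The Lang map is étale. So there is an integer $M$ with the following property, for all $x\in S$. If $f\equiv f^x\bmod t^M$, with coefficients in $\mathbb F[\epsilon]$, then $\Psi$ is smooth at $f$, and $\Psi(f)$ is $\sigma$-conjugate to $l_x$ by an integral point of $L$.

Fix a closed point $\infty\notin S$, and let $d$ be a large multiple of $p-1$. Choose $f_1,\dots,f_n\in K\otimes\mathbb F$ with $f\equiv f^x\bmod t^M$ at $S$ and with poles of order exactly $d$ above $\infty$. Elsewhere on $X\otimes\mathbb F$ we require them to be regular, with simple zeros that are distinct for distinct $j$. This is possible by the prime divisor theorem for ray classes.

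Let $D$ consist of $S$ and the images of these zeros, and put $l=\Psi(f)$. At $\infty$, the element $l$ is $\zeta(t^d)$ times an integral point, so it becomes integral after $\sigma$-conjugation by $\zeta(t^{d/(p-1)})$. Hence its torsor $\bar\rho$ is unramified on $Y$, and (i) holds. At $D\setminus S$ the element $l$ is simple, and Lemma 3.4 gives the crystals.

**Step 3.** Let classes in $H^1(\Pi_x,\bar{\mathfrak l})$ be given for $x\in D$. As $\Psi$ is smooth at $f$, they are represented by deformations $\Psi(f+\epsilon\dot f^x)$ over $K_x$. For large $d$ we have $H^1(X,\mathcal O_X(d\infty-MS))=0$. So there is a global $\dot f$ such that $\dot f-\dot f^x$ is divisible by $t^M$ for $x\in S$ and regular for $x\in D\setminus S$, and such that the only other pole of $\dot f$ is at $\infty$, of order at most $d$.

Then $\Psi(f+\epsilon\dot f)$ defines a class in $H^1(\Pi,\bar{\mathfrak l})$. It agrees with the given classes at $S$. At $D\setminus S$ it agrees with them modulo $\mathcal H_x$, by Lemma 3.4 (a). This proves (ii).

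Take a class as in (iii). Its image under the injective map $d\log$ is a rational form with values in $\bar V$. The form is regular outside $S\cup\{\infty\}$, by Lemma 3.4 (b). Its pole at $x\in S$ is bounded in terms of $l_x$, because the form is logarithmic over a splitting field of $\bar\rho_x$. At $\infty$ it vanishes to order at least $cd/(p-1)$. For large $d$ it is zero. ∎

**Corollary 4.2.** *Let $\Lambda\to\Lambda'$ be surjective. Let $\rho':\Pi\to L(\Lambda')$ be given, with matching framed admissible crystals at $D\setminus S$ whose reductions satisfy (ii). For $x\in S$, let $\rho_x$ be any lift of $\rho'|_{\Pi_x}$ to $\Lambda$. Then $\rho'$ and the crystals have matching lifts to $\Lambda$ such that, for $x\in S$, the restriction $\rho|_{\Pi_x}$ is conjugate to $\rho_x$ under $\ker(L(\Lambda)\to L(\Lambda'))$.*

**Proof:** We may assume that the kernel is killed by the maximal ideal. The representation lifts because $H^2(\Pi,\bar{\mathfrak l})=0$, and the crystals lift by Lemma 3.1. The discrepancies lie in the groups $H^1(\Pi_x,\bar{\mathfrak l})$ tensored with the kernel. We remove them using (ii), and then adjust the frames. ∎

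## §5. Virtual poles

We write the obstruction to globalizing $q$ as an equation depending on an element $\gamma\in\Pi$. Theorem 5.5 provides a $\gamma$ for which the given crystals are a non-degenerate solution.

### 5.1. The base point

We start from the data of Basic Theorem A, and we add to $S$ the following points and crystals:

- a point $x_0$, with the crystal $(1,0)$;
- for each $\alpha\in I$ a point $x_\alpha$, with the crystal $\mathcal L_\alpha$;
- finitely many points with constant crystals $(l,0)$, whose Frobenius elements meet all the conjugacy classes of the finite Frattini quotient of $L(\mathcal O)$.

Proposition 4.1 and Corollary 4.2 give $D$, a homomorphism $\rho:\Pi\to L(\mathcal O)$, and matching framed crystals $\mathcal C_x$ for $x\in D$. For $x\in S$ these are the given ones. No proper subgroup of a finite group meets all its conjugacy classes, so $\rho$ is surjective. From now on $V$ and $\mathfrak l$ have coefficients in $\mathcal O$.

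Let $r\le h$ be the index of connection. For $\alpha\in I$ there is a central cocharacter of $L$ with weight $-r$ on $V_\alpha$ and weight $0$ on the other summands of $V$. Since $r<p-1$, there is a unit $u\in\mathbb Z_p^\times$ with $u^r\not\equiv1\bmod p$, and the $r$-th powers of the units span $\mathcal O$ over $\mathbb Z_p$. The $L$-module $\bar V_\alpha$ is absolutely irreducible by [2]. Its highest weight is restricted, so it remains absolutely irreducible under $L(\mathbb F_p)$. Therefore
$$\mathbb Z_p[\Pi]\to\prod_{\alpha\in I}\mathrm{End}_{\mathcal O}(V_\alpha)\quad\text{is surjective.}\tag{9}$$
The group $L_E$ has an open orbit on $V_E$ by [25]. We fix $N\in V$ in this orbit, with all components $\bar N_\alpha\ne0$. By (9), $N$ generates $V$ over $\mathbb Z_p[\Pi]$.

### 5.2. The equation

Let $\mathcal Z(\Lambda)$ be the set of tuples $z=(\rho,(\mathcal C_x)_{x\in D},N)$. Here $\rho$ lifts $\bar\rho$ to $\Lambda$, each $\mathcal C_x$ is an isomorphism class of framed admissible crystals with representation $\rho|_{\Pi_x}$, and $N\in V_\Lambda$. Subsection 5.1 gives a point $z_0\in\mathcal Z(\mathcal O)$. We call $z$ *good* if its reduction satisfies (ii) of Proposition 4.1. By Lemma 3.1 and Corollary 4.2, $\mathcal Z$ is formally smooth at good points.

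Let $\mathbb W(z)$ be the Pontryagin dual of the group of cocycles $Z^1(\Pi,V_\Lambda^*)$. Since $H^2(\Pi,-)=0$, this construction is exact in the module. For $\gamma\in\Pi$ and $w\in V_\Lambda$, let $[\gamma]\otimes w\in\mathbb W(z)$ be the character $c\mapsto c(\gamma)(w)$. By local duality each $q(\mathcal C_x)$ also defines an element of $\mathbb W(z)$. Put
$$o_\gamma(z)=\sum_{x\in D}q(\mathcal C_x)+[\gamma]\otimes N\ \in\ \mathbb W(z).$$

Write $\mathbb W=\mathbb W(z_0)$. Restriction to coboundaries gives an exact sequence
$$0\to\mathbb H\to\mathbb W\to V\to0,\qquad\mathbb H=H^1(\Pi,V^*)^*=\bigoplus_{\alpha\in I}\mathbb H_\alpha.$$
The image of $o_\gamma$ in $V$ is $(\rho(\gamma)^{-1}-1)N$.

Let $\mathbb T$ be the module of lifts $z=(\rho_\epsilon,\dots,N_\epsilon)$ of $z_0$ to $\mathcal O[\epsilon]$. We write $\rho_\epsilon=(1+\epsilon\kappa_z)\rho$, with $\kappa_z\in Z^1(\Pi,\mathfrak l)$. Framed crystals have no automorphisms and $z_0$ is good, so the tangent functor at $z_0$ is exact. Hence $\mathbb T$, like $\mathbb W$, is torsion free and $\varpi$-adically complete, and its formation commutes with reduction mod $\varpi^n$. If $o_\gamma(z_0)=0$, then $o_\gamma(z)=\epsilon J_\gamma z$ defines a linear map $J_\gamma:\mathbb T\to\mathbb W$.

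**Lemma 5.1.** *The cokernel of $J_\gamma$ is finitely generated. The induced map of Banach spaces $\mathbb T_E\to\mathbb W_E$ is Fredholm of index $\dim L$.*

**Proof:** It suffices to show that $\bar J_\gamma$ has finite kernel and cokernel and has this index. The subspace $\bigoplus T_x^0\subset\bar{\mathbb T}$ is defined by $\kappa_z=0$ and $N_\epsilon=N$. By (7) and (ii), its codimension is
$$\dim V+\dim L+\sum_{x\in D}\big(\dim\mathcal H_x-h^0(\Pi_x,\bar{\mathfrak l})\big).$$
On this subspace $\bar J_\gamma$ is the composite of three maps. The first is $\bigoplus\delta$. The second is the dual of $\mathrm{res}$ for $\bar V^*$; by (7) and local duality, its index is $\sum_xh^2(K_x,\bar V(1))$. The third is the inclusion $\bar{\mathbb H}\subset\bar{\mathbb W}$, of index $-\dim V$. By Proposition 3.2 the total is $\dim L$. ∎

Let $\Pi^\flat$ be the group of those $\eta\in\ker\rho$ at which every cocycle in $Z^1(\Pi,\mathfrak l)$ vanishes. It is closed and normal in $\Pi$.

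**Lemma 5.2.** *The homomorphism $\Pi^\flat\to\mathbb H$, $\eta\mapsto[\eta]\otimes N$, is surjective.*

**Proof:** The image is closed. Let $c\in Z^1(\Pi,V^*)$ annihilate it. As $\Pi^\flat$ is normal and $N$ generates $V$, we have $c(\Pi^\flat)=0$. Choose $\tau\in\Pi$ such that $\rho(\tau)$ is central in $L$ and acts on $V^*$ by a scalar $u\not\equiv1\bmod\varpi$. For $\eta\in\ker\rho$ we have $[\tau,\eta]\in\Pi^\flat$, so $(u-1)c(\eta)=0$. Thus $c$ factors through $L(\mathcal O)$. The central element $\rho(\tau)$ shows that $H^1(L(\mathcal O),V^*)=0$, so $c$ is a coboundary. ∎

Let $\gamma_0\in\Pi_{x_0}$ be a Frobenius element. As $\rho(\gamma_0)=1$, we have $o_{\gamma_0}(z_0)\in\mathbb H$. By Lemma 5.2 the set
$$\Sigma=\{\gamma\in\Pi^\flat\gamma_0\mid o_\gamma(z_0)=0\}$$
is non-empty. For $\gamma\in\Sigma$, the image of $J_\gamma z$ in $V$ is $-\kappa_z(\gamma_0)N$. The value $\kappa_z(\gamma_0)\in\mathfrak l$ is arbitrary: deform $\mathcal C_{x_0}$ through constant crystals and apply Corollary 4.2. As $N$ lies in the open orbit, we get
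$$J_\gamma\mathbb T_E+\mathbb H_E=\mathbb W_E.\tag{10}$$

### 5.3. Supports

Let $z\in\mathbb T_E$. If $\xi\in\mathbb Q_p[\Pi]$ kills $N$, then $\rho_\epsilon(\xi)N_\epsilon=\epsilon\,w_\xi(z)$, where $w_\xi:\mathbb T_E\to V_E$ is linear and continuous. The vectors $w_\xi(z)$ form a $\mathbb Q_p[\Pi]$-submodule $W_z$ of $V_E$. By (9), $W_z$ is the sum of the $V_{\alpha,E}$ for $\alpha$ in a subset of $I$, which we call the *support* of $z$. For $I'\subset I$, the vectors with support in $I'$ form a closed subspace $\mathbb T_E^{I'}$. Taking $\xi\in(\eta-1)\mathbb Q_p[\Pi]$, we see that
$$\kappa_z(\eta)V_E\subset W_z\quad\text{for all }\eta\in\ker\rho.\tag{11}$$

**Lemma 5.3.** *For $\gamma\in\Sigma$ we have $\dim(\ker J_\gamma\cap\mathbb T_E^\emptyset)\le\dim L$.*

**Proof:** We show that every $z$ in this space is obtained by conjugating $z_0$ by an element $1+\epsilon b$ with $b\in\mathfrak l_E$.

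As $W_z=0$, the rule $\xi N\mapsto\xi N_\epsilon$ defines a $\mathbb Q_p[\Pi]$-linear section $s$ of $V_E[\epsilon]\to V_E$. The map $a\mapsto sa-as$ is a $\mathbb Q_p$-derivation of $E$ with values in $\mathrm{End}_{\mathbb Q_p[\Pi]}(V_E)=E^I$, so it is zero. Thus $s=1+\epsilon b$ with $b\in\mathrm{End}_E(V_E)$. Now $\mathfrak l_E$ is an $L$-stable direct summand of $\mathrm{End}_E(V_E)$, and it contains the invariants. As $\kappa_z$ has values in $\mathfrak l_E$, it follows that $b\in\mathfrak l_E$.

After subtracting the corresponding vector and scaling, we may assume that $z\in\mathbb T$, $\kappa_z=0$ and $N_\epsilon=N$. We must show that $z=0$. Let $\omega_x\in H^1(K_x,V(1))$ be the variations of the classes $q(\mathcal C_x)$. Their sum in $\mathbb W$ is zero.

Suppose that they are not all zero, and divide them by the largest possible power of $\varpi$. For $x\in D\setminus S$ the divided class still comes from a deformation with constant $\rho$. Indeed, by the injectivity in Lemma 3.4 (b), such a deformation is divisible by $\varpi$ whenever its class is. By (8), the reductions of the divided classes come from a non-zero element of $H^1(Y,\bar V(1))$. This contradicts (iii) of Proposition 4.1.

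So all $\omega_x$ vanish, and each framed local deformation is trivial over $\mathcal K_x$. By de Jong's theorem [9, Thm. 1.1], restriction of $F$-isocrystals from $k_x[[t]]$ to $k_x((t))$ is fully faithful. Hence the trivializing cochain has coefficients in $R_x[1/p]\cap\mathcal K_x=R_x$, and $z=0$. ∎

**Lemma 5.4.** *Let $\gamma\in\Sigma$. Let $\alpha\ne\alpha'$ in $I$ be joined in the Dynkin diagram by a path with no other node in $I$. Then there is a vector $z\in\mathbb T_E$ whose support contains $\alpha'$ and for which $J_\gamma z\in\mathbb H_{\alpha,E}$.*

**Proof:** Put $x=x_\alpha$. The frame at $x$ identifies $\alpha^\vee$ with a conjugate element $e_\alpha^\vee\in\mathfrak l$. This element acts non-trivially on $\bar V_{\alpha'}$, because the sum of the nodes of the path other than $\alpha$ pairs with $\alpha^\vee$ to $-1$, $-2$ or $-3$.

For $s$ prime to $p$, take $\eta_s$ and $j$ from Lemma 3.5. By Corollary 4.2 there is a first order deformation of $\rho$ and of the crystals away from $x$ whose cocycle is cohomologous to $\eta_se_\alpha^\vee$ on $\Pi_x$. Its multiple by $p^j$ extends to $x$, by Lemma 3.5. Dividing again by $p^j$, we get a vector $z_s\in\mathbb T_E$ with an integral cocycle. The image of $o_\gamma$ modulo $\mathbb H_\alpha$ does not involve the crystal at $x$, since its class $q$ has values in $V_\alpha$. So the image of $J_\gamma z_s$ in $(\mathbb W/\mathbb H_\alpha)_E$ lies in $\mathbb W/\mathbb H_\alpha$.

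Let $\mathbb T_0\subset\mathbb T$ be defined by $\kappa_z\equiv0\bmod\varpi$. It has finite index, so the module $Q=\mathbb W/(\mathbb H_\alpha+J_\gamma\mathbb T_0)$ is finitely generated. The group $\rho(\Pi_x)$ is topologically finitely generated. So only finitely many homomorphisms $\Pi_x\to\mathbb F$ vanish on $\Pi_x\cap\ker\rho$. Choose more values of $s$ than $Q$ has generators, all larger than the conductors of these homomorphisms.

Some combination $\sum a_sz_s$, with the $a_s\in\mathcal O$ not all divisible by $\varpi$, maps to zero in $Q$. Correcting it by an element of $\mathbb T_0$, we get $z$ with $J_\gamma z\in\mathbb H_{\alpha,E}$. On $\Pi_x\cap\ker\rho$ we have $\kappa_z\equiv(\sum a_s\eta_s)e_\alpha^\vee\bmod\varpi$, and $\sum\bar a_s\bar\eta_s$ does not vanish on this group. By (11) the support of $z$ contains $\alpha'$. ∎

**Theorem 5.5.** *There is an element $\gamma\in\Sigma$ for which $J_\gamma:\mathbb T\to\mathbb W$ has finite cokernel.*

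**Proof:** Choose $\gamma\in\Sigma$ for which $\ker J_\gamma\subset\mathbb T_E$ has the least dimension. Among these, choose $\gamma$ so that the union $I_0$ of the supports of the vectors of $\ker J_\gamma$ is maximal. Put $J=J_\gamma$. We claim that
$$\mathbb H_{\alpha,E}\subset J\,\mathbb T_E^{I_0}\quad\text{for all }\alpha\in I_0.\tag{12}$$

Take $z\in\ker J$ with $\alpha$ in its support. Choose $\xi=\sum a_i\tau_i\in\mathbb Z_p[\Pi]$ with $\xi N=0$ and $w_\xi(z)=p^aN_\alpha$ for some $a$. For $\eta\in\Pi^\flat$ put $\eta'=\prod_i\tau_i^{-1}\eta^{a_i}\tau_i$, with the exponents lifted to $\widehat{\mathbb Z}$. Every $\rho_\epsilon$ is trivial on $\Pi^\flat$, so $[\eta']\otimes N_\epsilon=[\eta]\otimes\xi N_\epsilon$. Hence for $s\in\mathbb Z$ we have $\eta'^s\gamma\in\Sigma$, and the corresponding operator is $J+sJ'$, where $J'=[\eta]\otimes w_\xi(\cdot)$.

Let $s$ run through high powers of $p$. On a closed complement of $\ker J$, the operators $J+sJ'$ are uniformly bounded below. So $\ker(J+sJ')$ projects injectively to $\ker J$. By minimality the projection is bijective. Thus $\ker(J+sJ')$ contains a vector $z+sz_s$ with $z_s$ in the complement. We have $(J+sJ')z_s=-J'z$, so $z_s$ converges to a vector $z'$ with $Jz'=-J'z$.

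The same approximation applies to every vector of $\ker J$. So for small $s$ the supports of the vectors of $\ker(J+sJ')$ cover $I_0$. By maximality they are contained in $I_0$. Hence $z_s$ and $z'$ lie in $\mathbb T_E^{I_0}$. Finally $J'z=p^a[\eta]\otimes N_\alpha$ runs through $p^a\mathbb H_\alpha$ as $\eta$ varies, by Lemma 5.2. This proves (12).

Suppose that $\emptyset\ne I_0\ne I$. Choose $\alpha\in I_0$ and $\alpha'\notin I_0$ as in Lemma 5.4. By (12), the vector given by that lemma lies in $\mathbb T_E^{I_0}+\ker J=\mathbb T_E^{I_0}$. This is a contradiction.

If $I_0=I$, then $J$ is surjective over $E$ by (10) and (12). If $I_0=\emptyset$, then it is surjective over $E$ by Lemmas 5.1 and 5.3. As the cokernel over $\mathcal O$ is finitely generated, it is finite. ∎

## §6. Proofs of the Basic Theorems

### 6.1. Proof of Basic Theorem A

Take $\gamma$ from Theorem 5.5, and let $\varpi^c$ kill the cokernel of $J_\gamma$. Put $\Lambda=\mathcal O/\varpi^{n_0}$, where $n_0\ge2c+1$ is large.

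**Part I. An actual pole.** By Chebotarev's theorem there are Frobenius elements $\gamma_n\to\gamma$ at closed points $v_n\in Y$. Then $o_{\gamma_n}(z_0\otimes\Lambda)\to0$. By Subsection 4.1 the continuous map
$$\bigoplus_{x\in D}H^1(K_x,V_\Lambda(1))\to\mathbb W/\varpi^{n_0}\tag{13}$$
has finite kernel and cokernel. So it restricts to a homeomorphism between open subgroups, and $o_{\gamma_n}$ is cancelled by unique small changes of the classes $q(\mathcal C_x)$. Lemma 2.3 realizes these changes. We get points $z_n\to z_0\otimes\Lambda$ of $\mathcal Z(\Lambda)$, with the same $\rho$ and $N$, such that $o_{\gamma_n}(z_n)=0$.

For large $n$ the point $z_n$ is good. Condition (3) is clearly open. For (ii), it suffices to see that each of the finitely many classes in $\mathcal H_x$ persists. The reduction map from $H^1(K_x,V_{\mathbb F[\epsilon]}(1))$ to $H^1(K_x,\bar V(1))$ has finite cokernel, so it is open. Thus Lemma 2.3 applies to $\mathbb F[\epsilon]\to\mathbb F$ and gives the persistence.

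Let $J_n$ be the linearization of $o_{\gamma_n}$ at $z_n$. We claim that for large $n$ its image contains $\varpi^c\mathbb W/\varpi^{n_0}\mathbb W$. If not, then along a subsequence there are elements $w_n$ of this compact group that lie outside the image of $J_n$ and converge to some $w$. Choose a lift $\dot z$ of $z_0\otimes\Lambda$ to $\Lambda[\epsilon]$ with $o_\gamma(\dot z)=\epsilon w$. Then $o_{\gamma_n}(\dot z)-\epsilon w_n\to0$. Cancel this difference by small changes of the classes $q$, using (13) for $\Lambda[\epsilon]$. By uniqueness these changes lift the previous ones. Lemma 2.3 gives lifts $\dot z_n$ of $z_n$ with $o_{\gamma_n}(\dot z_n)=\epsilon w_n$, a contradiction.

Fix a large $n$, and put $v=v_n$ and $\gamma_v=\gamma_n$.

**Part II. Newton's method.** Let $j\ge n_0$. Suppose that $z\in\mathcal Z(\mathcal O/\varpi^j)$ satisfies $o_{\gamma_v}(z)=0$ and $z\equiv z_n\bmod\varpi^{c+1}$. As $z$ is good, it has a lift $\tilde z$ mod $\varpi^{j+1}$, and $o_{\gamma_v}(\tilde z)$ is divisible by $\varpi^j$.

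The ideal $(\varpi^{j-c})/(\varpi^{j+1})$ has square zero. So the lifts of $z\bmod\varpi^{j-c}$ form a torsor under the tangent module mod $\varpi^{c+1}$. On this torsor $o_{\gamma_v}$ is affine, with linear part $\varpi^{j-c}J_n$. By Part I we can change $\tilde z$ into a solution mod $\varpi^{j+1}$.

In the limit we get $z\in\mathcal Z(\mathcal O)$ with $o_{\gamma_v}(z)=0$ and $z\equiv z_n\bmod\varpi^{n_0-c}$. We now write $z=(\rho,(\mathcal C_x),N)$. As $n_0$ and $n$ are large, the crystals at $S$ satisfy the required congruences, $\rho$ is surjective, and all $N_\alpha$ are non-zero.

**Part III. Gluing.** The equation $o_{\gamma_v}(z)=0$ implies that $\rho(\gamma_v)N=N$. So a uniformizer $t_v$ gives classes $N\otimes t_v^{\pm1}\in H^1(K_v,V(1))$. By local class field theory one of them, say $q_v$, pairs with the unramified cocycles as $[\gamma_v]\otimes N$ does.

Hence the character $q_v+\sum q(\mathcal C_x)$ of $H^1(Y\setminus\{v\},V^*)$ vanishes on the classes unramified at $v$. We make it zero by adding to $q_v$ an element of $H^1(k_v[[t_v]],V(1))$. By (8) for $Y\setminus\{v\}$, there is a class $q\in H^1(Y\setminus\{v\},V(1))$ with these localizations. Here we apply (8) modulo each power of $\varpi$; the resulting classes are compatible because localization is injective.

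Fix a formal lift of $X$. Cover it by charts that each contain at most one point of $D\cup\{v\}$, with $\sigma(t)=t^p$ for the coordinate at that point. Away from $D$, Proposition 2.1 turns $(\rho,q)$ into an ordinary crystal on each chart, with a logarithmic pole at $v$. For $x\in D$ the same proposition identifies this crystal with $\mathcal C_x$ over $\mathcal K_x$. Formal gluing, modulo each power of $p$, extends it across $x$.

On overlaps, Lemma 2.2 and Proposition 2.1 give unique isomorphisms that induce the identity on $\rho$. By uniqueness they satisfy the cocycle condition. This gives the crystal on $(X,v)$.

**Part IV. Monodromy.** We work over $\overline{\mathbb Q}_p$ and denote the images of $L$ and $P$ in $G^{\rm ad}$ by the same letters. Let $M\subset G^{\rm ad}$ be the monodromy group. It contains the monodromy group $M'\subset P$ of the convergent $F$-isocrystal on $Y\setminus\{v\}$.

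Subobjects of the associated graded $F$-isocrystals decompose according to slope, and their pieces correspond to subrepresentations under $\rho$. As $\rho$ is surjective, $M'$ maps onto $L$. After conjugation, $M'\supset L$. If $\mathrm{Lie}\,M'$ did not contain $V_\alpha$, then the extension classified by the component $q_\alpha$ would split up to isogeny. This is impossible, because $q_\alpha$ has order $\pm N_\alpha\ne0$ at $v$. As $V$ generates $\mathfrak g_{<0}$, we get $M'=P$.

So $M$ is parabolic. If $M\ne G^{\rm ad}$, then for some $\alpha\in I$ the $r$-th power $\chi$ of the fundamental weight of $\alpha$ is a character of $M$. It gives an $F$-isocrystal of rank one on $X\setminus\{v\}$. Hence $\chi\circ\rho$ is unramified at $x_\alpha$. But there the $L$-part mod $\varpi$ is $\alpha^\vee(t^{-1})$. So on inertia $\chi\circ\bar\rho$ is the $r$-th power of a character of order $p-1>r$. This contradiction shows that $M=G^{\rm ad}$. ∎

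### 6.2. Proof of Basic Theorem B

Part (a) follows from Basic Theorem A and Lemma 3.3. By Vasiu's boundedness principle [22, Main Thm. A], there is an $m$ such that the isomorphism class of $g\mu(p)\sigma$ over $\overline{\mathbb F}_p$ depends only on $g\bmod p^m$. This reduction is defined over a finite field, and infinitely many fields $k_x$ contain that field. So (b) follows from (a). ∎

### 6.3. Proof of Basic Theorem C

Take $I=\Delta$, and let $c_x\in\mathcal D_x$ for $x\in S$. Choose $E$ so that it contains $\sqrt p$ and the rings $W(k_x)$, and so that each $c_x$ has a representative $s_x\in T(E)$. The element $\tau=(2\mu_0)(\sqrt p)\in G(E)$ differs from $\mu(p)$ by a central element. So the Frobenius $g\tau\sigma$ turns every crystal into an $F$-isocrystal with $G$-structure.

Put $d=[k_x:\mathbb F_p]$, and let $U_B$ be the unipotent radical of $B$. If $\lambda\le\lambda'$ are dominant cocharacters of $T$, then $G(\mathcal O)\lambda'(\varpi)G(\mathcal O)$ meets $\lambda(\varpi)U_B(E)$, by [20]. We may take $s_x$ to have dominant valuation. Then $s_xU_B(E)$ meets $G(\mathcal O)\tau^dG(\mathcal O)$. Hence $c_x$ is the class of the semisimple part of $g_x'\tau^d$ for some $g'_x\in G(\mathcal O)$.

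Take $g_x=(g_x',1,\dots,1)$ in $G(W(k_x)\otimes\mathcal O)=G(\mathcal O)^d$. The linear map $(g_x\tau\sigma)^d$ then has class $c_x$. By Basic Theorem B (a), we get overconvergent $F$-isocrystals on curves $X\setminus\{v\}$ with monodromy group $G$, whose Frobenius classes at $S$ are arbitrarily close to the $c_x$.

For a curve over a finite field, Drinfeld [6] proved that the pro-semisimple completions of the $\ell$-adic and of the overconvergent fundamental groups are isomorphic over $\overline{\mathbb Q}$, compatibly with Frobenius classes. So each of our $F$-isocrystals has an $\ell$-adic companion with values in $G$ and Zariski dense image. This proves (b).

For (a), take $G=SL_n$. The standard representation gives an irreducible overconvergent $F$-isocrystal of rank $n$ with trivial determinant. By Abe's theorem [1], it corresponds to a cuspidal representation of $PGL_n(\mathbb A_K)$ that is unramified outside $v$ and whose Satake parameters are the Frobenius eigenvalues. The eigenvalue of $T_{x,i}$ is $|k_x|^{i(n-i)/2}$ times the $i$-th elementary symmetric function of the Satake parameters. By the theory of Newton polygons, these $n-1$ functions map $\mathcal D_x$ bijectively onto $\overline{\mathbb Z}_p^{\,n-1}$. This proves (a). ∎
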